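# A strong form of the two-parameter non-commutative central limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The central limit theorems of Speicher and Blitvić show that normalized sums of random Jordan–Wigner matrices converge in moments to $q$-Gaussian and $(q,t)$-Gaussian operators. We determine exactly when the operator norms of all polynomials converge as well. This happens if and only if the commutation coefficient $\mu$ satisfies $t\|\mu\|_\infty^2\le1$. In particular, Speicher's random sign model converges strongly to the $q$-Gaussian family for every $-1<q<1$. We prove the same for mixed $q$-Gaussians with arbitrary off-diagonal parameters in $[-1,1]$.

## 1. Introduction

### The model

Fix $t>0$, $|q|<t$ and $d\ge1$. Let $\mu$ be a non-vanishing real random variable with $\mathbb E\mu=q/t$ and $\mathbb E\mu^2=1$. Let $\mu_{ij}=\mu_{ji}$, for $i<j$, be independent copies of $\mu$. Split $[dN]=\{1,\dots,dN\}$ into consecutive blocks $B_1,\dots,B_d$ of size $N$.

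On the Hilbert space with orthonormal basis $(e_A)_{A\subset[dN]}$, Blitvić's Jordan–Wigner matrices $b_i$ are given by
$$
b_i^*e_A=\mathbf 1_{i\notin A}\Big(\prod_{j\in A}w_{ij}\Big)e_{A\cup\{i\}},\qquad
w_{ij}=\begin{cases}\sqrt t\,\mu_{ij},&j<i,\\ \sqrt t,&j>i.\end{cases}
$$
Put $S_a=N^{-1/2}\sum_{i\in B_a}b_i$. Let $S_1^\infty,\dots,S_d^\infty$ be the annihilation operators of $d$ orthonormal vectors on the $(q,t)$-Fock space [4] over an infinite-dimensional Hilbert space. They are bounded when $t\le1$. The operators $s_a=S_a^\infty+S_a^{\infty*}$ are the $(q,t)$-Gaussians.

### Previous results

Blitvić's central limit theorem [5], applied to these matrices with bounded $\mu$, says that the vacuum $*$-moments of $(S_a)$ converge almost surely to those of $(S_a^\infty)$. The case $t=1$, $\mu=\pm1$ is Speicher's theorem [15], in the matrix form of Biane [3]. Versions for mixed $q$-Gaussians [12] and for type B [6] also concern moments. Moments do not detect outlying eigenvalues.

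Convergence of the norms of all polynomials, called *strong convergence* [11], has recently been proved for other models of $q$-Gaussians.

- Caspers and Chen [9] treat $|q|<\sqrt2-1$. They use graph products of semicirculars, which are then approximated by tensor GUE matrices. They point out that Speicher's theorem does not control norms.
- Davis [10] constructs Gaussian matrices that converge strongly to any mixed $q$-Gaussian family with all $|q_{ab}|<1$.
- Bandeira, Kunisky, Nizić-Nikolac, Pesenti and Wang [2] prove strong convergence of a single directed Kikuchi matrix to a $q$-Gaussian, in an iterated limit.
- For parameters $q_{ab}\in\{0,1\}$ with $q_{aa}=0$, strong models are given in [13, 14].

To my knowledge, norm convergence was not known for the matrices of Speicher and Blitvić, even for a single sum.

### New results

Let $\|\mu\|_\infty\in[1,\infty]$ be the essential supremum of $|\mu|$.

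**Theorem 1.**

1. If $t\|\mu\|_\infty^2\le1$, then almost surely, for every non-commutative polynomial $P$,
$$\lim_{N\to\infty}\|P(S_1+S_1^*,\dots,S_d+S_d^*)\|=\|P(s_1,\dots,s_d)\|.$$
2. If in addition $t<1$, then almost surely $\|P(S,S^*)\|\to\|P(S^\infty,S^{\infty*})\|$ for every polynomial $P$ in $2d$ variables.
3. If $t\|\mu\|_\infty^2>1$, then almost surely $\|S_1+S_1^*\|$ grows at least exponentially in $N$.

Random signs satisfy the hypothesis of part 1 whenever $|q|<t\le1$. Part 2 fails at $t=1$: the matrix $S_1S_1^*-qS_1^*S_1$ then has normalized trace $(1-q)/2$, whereas the corresponding limit operator is the identity.

A norm statement has to concern specific operators, because it cannot follow from the abstract hypotheses of [5]. Indeed, tensor the $b_i$ with independent classical variables uniform on $\{0,\sqrt2\}$. This preserves those hypotheses and the limiting moments, but multiplies $\|S_1+S_1^*\|$ by at least $\sqrt2$.

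The hard case of Theorem 1 is $t=1$, and we prove more there. Let $Q=(q_{ab})$ be a symmetric $d\times d$ matrix with entries in $[-1,1]$ and $|q_{aa}|<1$ for all $a$. Let $\varepsilon_{ij}=\varepsilon_{ji}$, for $i<j$, be independent signs with $\mathbb E\varepsilon_{ij}=q_{ab}$ when $i\in B_a$ and $j\in B_b$. Define
$$
x_ie_A=\Big(\prod_{j\in A,\ j<i}\varepsilon_{ij}\Big)e_{A\triangle\{i\}},\qquad Z_a=N^{-1/2}\sum_{i\in B_a}x_i .
$$
The $x_i$ are self-adjoint unitaries with $x_ix_j=\varepsilon_{ij}x_jx_i$ for $i\ne j$.

The *$Q$-Gaussian family* [7] is a tuple $s=(s_a)$ of bounded self-adjoint operators. It generates a $C^*$-algebra with a faithful trace $\tau_Q$. The moment $\tau_Q(s_{a_1}\cdots s_{a_r})$ is the sum, over pairings that join only equal indices, of the product of $q_{ab}$ over all crossings of an $a$-pair with a $b$-pair.

**Theorem 2.** Almost surely, $\|P(Z)\|\to\|P(s)\|$ for every polynomial $P$. In particular, for i.i.d. signs of mean $q\in(-1,1)$,
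$$N^{-1/2}\|x_1+\dots+x_N\|\longrightarrow \frac2{\sqrt{1-q}}.$$

As usual, it follows that the spectra of self-adjoint polynomials converge in the Hausdorff metric and that $C^*(s)$ is an MF algebra. Theorem 2 covers the parameter ranges of [9] and [10], and also allows $q_{ab}=\pm1$ for $a\neq b$. It uses the original matrices of size $2^{dN}$ and a single limit. We do not treat matrix coefficients of growing size, which [9] does for its own model.

### Method

The logarithm of the dimension is comparable to the number of summands. Standard matrix concentration therefore gives only the trivial order $\|Z_a\|=O(\sqrt N)$.

We add the generators one at a time. A new generator almost entirely maps vectors of very high energy to vectors of lower energy, and a trace inequality (Lemma 3) converts this into a norm bound. A first application gives $\|Z_a\|=O(1)$. A second application, to a high power of $P(Z)$ and a small fraction of the generators, gives the sharp constant.

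Iterating the Golden–Thompson inequality is an idea of Ahlswede and Winter [1]. Approximate $q$-commutation relations controlled by a sign matrix appear in [8, 9]. We also use Lindeberg's replacement method and a form of Fell's absorption principle.

## 2. Conventions

Sections 2–6 concern the sign model. Constants may depend on $d$, $Q$ and fixed polynomials, and $N$ is large.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-r})$ for every $r$, uniformly in any indices or subsets of $[dN]$ involved. Polynomially many such events may be intersected. Markov's inequality gives:

**(A)** If $0\le Y\le N^C$ always, and $Y\le y$ w.o.p. for a deterministic $y$, then $\mathbb E[Y\mid\mathcal G]\le y+1/N$ w.o.p., for any $\sigma$-field $\mathcal G$.

Let $\mathcal A$ be the algebra generated by the $x_i$, and $\tau$ the normalized trace. The increasingly ordered products $x_A$ form an orthonormal basis of $L^2(\mathcal A,\tau)$. Identifying $e_A$ with $x_A$, the algebra acts by left multiplication. The *degree* of $y\in\mathcal A$ is the largest $|A|$ in its expansion.

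Let $\mathcal A_T$ be the span of the $x_A$ with $A\subset T$, and let $E_T$ be the orthogonal projection onto it. Then $E_T$ is a conditional expectation. The norm of $y\in\mathcal A_T$ can be computed on $L^2(\mathcal A_T)$.

For a sign vector $\chi$, put $\chi^A=\prod_{i\in A}\chi_i$, $U_\chi x_A=\chi^Ax_A$ and $\alpha_\chi(y)=U_\chi yU_\chi$. Thus $\alpha_\chi(x_i)=\chi_ix_i$. If $n\notin T$ and $\chi_i=\varepsilon_{ni}$, then $x_nyx_n=\alpha_\chi(y)$ for $y\in\mathcal A_T$. On
$$L^2(\mathcal A_{T\cup\{n\}})=L^2(\mathcal A_T)\oplus L^2(\mathcal A_T)x_n\cong L^2(\mathcal A_T)\otimes\mathbb C^2$$
we have
$$
y\cong y\otimes1,\qquad x_n\cong U_\chi\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}.\tag{1}
$$

For a word $w=(i_1,\dots,i_r)$, write $x_w=x_{i_1}\cdots x_{i_r}$. Then $\tau(x_w)=0$ unless every letter occurs an even number of times. In that case $\tau(x_w)$ is the product of the $\varepsilon_{ij}$ over a set of pairs determined by $w$. Hence
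$$
|\mathbb E\tau(x_w)|=\mathbb E_{|Q|}\tau(x_w)\le1,\tag{2}
$$
where $\mathbb E_{|Q|}$ refers to the model with means $|q_{ab}|$.

Only words in which each letter occurs exactly twice contribute to the limit of $\mathbb E\tau(P(Z))$, so this limit is $\tau_Q(P(s))$. Changing all signs at one index changes $\tau(P(Z))$ by $O(1/N)$. By the bounded differences inequality, $\tau(P(Z))\to\tau_Q(P(s))$ almost surely; this is Speicher's theorem. Since $\tau_Q$ is faithful,
$$
\liminf_N\|P(Z)\|\ge\|P(s)\|\quad\text{almost surely.}\tag{3}
$$

We also use a standard consequence of Hoeffding's inequality and a net argument. Let $\Xi$ be a symmetric $n\times n$ matrix with entries bounded by $2$, whose entries above the diagonal are independent and centered. Then, for absolute constants $c,C>0$,
$$
\mathbb P(\|\Xi\|>\Lambda\sqrt n)\le e^{-c\Lambda^2n}\qquad(\Lambda\ge C).\tag{4}
$$

## 3. A trace inequality

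Given $g,\eta,\beta>0$, put $F(x)=\max(x,g+2\eta)$ and $\Phi(H)=\operatorname{Tr}e^{\beta F(H)}$.

**Lemma 3.** Let $H$ be a fixed Hermitian matrix and $V$ a random one of the same size. Suppose that, for some $h,\sigma>0$ and an integer $m\ge1$,
$$
\|V\|\le h\le\eta/2,\qquad \|\mathbb E\,VH^{2m}V\|\le h^2g^{2m},\qquad\|\mathbb EV^{2m}\|\le\sigma^{2m}.
$$
Let $\kappa=\max\{g/(g+\eta),1/4\}$. Then
$$
\mathbb E\,\Phi(H+V)\le\big(e^{16\beta\sigma^2/\eta}+e^{2\beta h}\kappa^m\big)\Phi(H).
$$

*Proof.* Let $\Pi_+$ be the spectral projection of $H$ for $(g+\eta,\infty)$, and let $\Pi_-=1-\Pi_+$. Then
$$V=\Pi_+V\Pi_++(\Pi_-V+V\Pi_-)-\Pi_-V\Pi_-.$$
We have $\Pi_-V+V\Pi_-\le\frac\eta2\Pi_-+\frac2\eta V^2$ and $-\Pi_-V\Pi_-\le\frac\eta2\Pi_-$. Also $H+\eta\Pi_-\le F(H)$. Hence
$$H+V\le Y:=F(H)+|\Pi_+V\Pi_+|+2V^2/\eta .$$
Since $Y\ge g+2\eta$, monotonicity of eigenvalues gives $\Phi(H+V)\le\operatorname{Tr}e^{\beta Y}$. By convexity of $\operatorname{Tr}\exp$ and the Golden–Thompson inequality,
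$$
\Phi(H+V)\le\tfrac12\operatorname{Tr}\Big[e^{\beta F(H)}\big(e^{2\beta|\Pi_+V\Pi_+|}+e^{4\beta V^2/\eta}\big)\Big].\tag{5}
$$

From $\Pi_+\le(g+\eta)^{-2m}H^{2m}$ we get $\mathbb E\|\Pi_+V\Pi_+\psi\|^2\le h^2\kappa^{2m}$ for unit vectors $\psi$. So $\mathbb E|\Pi_+V\Pi_+|\le h\kappa^m$. Since $e^{2\beta x}\le1+e^{2\beta h}x/h$ on $[0,h]$,
$$\mathbb Ee^{2\beta|\Pi_+V\Pi_+|}\le1+e^{2\beta h}\kappa^m.$$
For $|x|\le h$ we have $e^{4\beta x^2/\eta}\le e^{16\beta\sigma^2/\eta}+e^{2\beta h}(x/2\sigma)^{2m}$. Therefore
$$\mathbb Ee^{4\beta V^2/\eta}\le e^{16\beta\sigma^2/\eta}+e^{2\beta h}4^{-m}.$$
Insert both bounds into (5). ∎

## 4. Bounds up to constants

**Lemma 4.** Suppose the signs are i.i.d. with mean $q\in(-1,1)$. There are $c,\Lambda_0,N_0>0$, depending only on $q$, such that
$$\mathbb P\big(\|x_1+\dots+x_N\|>\Lambda\sqrt N\big)\le e^{-c\Lambda N}\qquad(\Lambda\ge\Lambda_0,\ N\ge N_0).$$

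*Proof.* Let $M_l=N^{-1/2}\sum_{i\le l}x_i$, acting on $L^2(\mathcal A_{[l]})$. Its spectrum is symmetric, since some $\alpha_\chi$ sends it to $-M_l$. Let $\Xi_l=(\varepsilon_{ij}-q)_{i,j\le l}$, where $\varepsilon_{ii}:=-1$. Let $\Gamma_l$ be the event that $\|\Xi_l\|\le\Lambda\sqrt N$ and $\|M_i\|\le\Lambda$ for all $i\le l$.

Fix the signs inside $[l]$ so that $\Gamma_l$ holds. Put $\chi_i=\varepsilon_{l+1,i}$ for $i\le l$, and $m=\lfloor\sqrt N\rfloor$. The space $L^2(\chi)$ is a tensor product of two-dimensional spaces with orthonormal bases $1,\ (\chi_i-q)/\sqrt{1-q^2}$. Let $c_i$ be the lowering operator in the $i$th factor. Multiplication by $\chi_i$ equals
$$q+\sqrt{1-q^2}\,(c_i+c_i^*)-2q\,c_i^*c_i.$$
On $L^2(\chi)\otimes L^2(\mathcal A_{[l]})$, put $a_i=c_i\otimes x_i$ and $G=N^{-1/2}\sum_i a_i$. Then
$$
\alpha_\chi(M_l)=qM_l+\sqrt{1-q^2}\,(G+G^*)-2qN^{-1/2}\sum_i c_i^*c_i\otimes x_i.
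$$
The relations $a_ia_j^*=\delta_{ij}+\varepsilon_{ij}a_j^*a_i$ give
$$
GG^*=\frac lN+qG^*G+\frac1N\sum_{i,j}(\Xi_l)_{ij}a_j^*a_i .
$$

Restrict to polynomials of degree at most $m$ in $\chi$. There $\sum_i a_i^*a_i\le m$. If $\nu$ is the norm of $G^*$ on this subspace, then $G$ has norm at most $\nu$ on it, and so $\nu^2\le1+|q|\nu^2+\Lambda$. Thus $\alpha_\chi(M_l)$ has norm at most
$$|q|\Lambda+2\sqrt{(1+\Lambda)/(1-|q|)}+2$$
on this subspace. Put $\eta=(1-|q|)\Lambda/5$ and $g=|q|\Lambda+\eta$. For large $\Lambda$ the last bound is at most $g$. Each application of $\alpha_\chi(M_l)$ raises the degree in $\chi$ by at most one, so
$$\|\mathbb E_\chi\alpha_\chi(M_l)^{2m}\|\le g^{2m}.$$

By (1), Lemma 3 applies to $H=M_l\oplus M_l$ and $V=N^{-1/2}x_{l+1}$, with $h=\sigma=N^{-1/2}$. Here $\kappa<1$ depends only on $q$. Take $\beta=\frac N4\log(1/\kappa)$. Then $e^{2\beta h}\kappa^m\le1/N$ for large $N$. By induction on $l\le N$,
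$$\mathbb E[\mathbf 1_{\Gamma_{l-1}}\Phi(M_l)]\le2^l\exp\big(\beta(g+2\eta)+16\beta/\eta+1\big).$$
Since $\Lambda=g+4\eta$, Markov's inequality gives $\mathbb P(\Gamma_{l-1},\ \|M_l\|>\Lambda)\le e^{-\beta\eta}$ for large $\Lambda$. If $\|M_N\|>\Lambda$, then either one of these $N$ events occurs or $\|\Xi_N\|>\Lambda\sqrt N$. Now use (4). ∎

In particular, $\|Z_a\|=O(1)$ w.o.p. Integrating the tail bound gives $\mathbb E\|Z_a\|^{rN}\le C_r^N$ for each fixed $r$.

**Lemma 5.** Fix $r$. For any deterministic coefficients with $|\gamma(u)|\le1$, w.o.p.
$$\Big\|\sum_{u\in[dN]^r}\gamma(u)x_u\Big\|\le C_rN^{r/2}.$$
The constant and the probability bound are uniform in $\gamma$.

*Proof.* Let $y$ be the sum divided by $N^{r/2}$. Expanding into words and using (2),
$$
\mathbb E\|y\|^{2N}\le2^{dN}\,\mathbb E\tau\big((y^*y)^N\big)\le2^{dN}\,\mathbb E_{|Q|}\tau\big((Z_1+\dots+Z_d)^{2rN}\big)\le C^N .
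$$
Apply Markov's inequality. ∎

Next we reveal the generators one at a time. Let $T_0\subset\dots\subset T_L=[dN]$ be a deterministic chain with $T_l=T_{l-1}\sqcup\{n_l\}$. Let $\mathcal F_l$ be generated by the signs inside $T_l$, and put
$$\mathbb E_ly=\mathbb E[E_{T_l}y\mid\mathcal F_l].$$
The expectation is taken coefficientwise, or equivalently for matrices on $L^2(\mathcal A_{T_l})$.

Let $f$ be a fixed polynomial in $Z$. Expand it as $\sum_wc(w)x_w$, where the words have bounded length and $c(w)=O(N^{-|w|/2})$. Let $f^{[n]}$ be the sum of the terms in which the letter $n$ occurs exactly once. Define
$$
v_l=\mathbb E_lf^{[n_l]},\qquad y_l=\mathbb E_0f+v_1+\dots+v_l.\tag{6}
$$

**Lemma 6.** W.o.p., $\|\mathbb E_lf-y_l\|\le N^{-1/4}$ for all $l$.

*Proof.* Consider $(\mathbb E_i-\mathbb E_{i-1})f$. Words without $n_i$ contribute zero, and words containing it once contribute $v_i$. The sum of the terms of $f$ containing $n_i$ at least three times has norm $O(N^{-3/2})$ w.o.p., because $\|Z_a\|=O(1)$. By (A), these terms contribute $O(N^{-1/2})$ in total. (Apply (A) after multiplying by $N^{3/2}$.) It remains to bound
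$$\rho=\sum_{i\le l}\ \sum_{w:\ n_i\text{ occurs twice}}c(w)(\mathbb E_i-\mathbb E_{i-1})x_w .$$

Let $O(w)$ be the set of letters of odd multiplicity in $w$. Let $w^\circ$ be the subword formed by all occurrences of these letters. Then $x_w=\epsilon_wx_{w^\circ}$, where $\epsilon_w$ is a product of signs, each involving a letter of $w$ outside $O(w)$. For the words in $\rho$,
$$(\mathbb E_i-\mathbb E_{i-1})x_w=\mathbf 1_{O(w)\subset T_{i-1}}\big(\mathbb E[\epsilon_w|\mathcal F_i]-\mathbb E[\epsilon_w|\mathcal F_{i-1}]\big)x_{w^\circ}.$$

For $J\subset[dN]$, define $\rho^J$ by keeping only the words whose set of letters meets $J$ exactly in $O(w)$, and weighting each by $2^{\#\{\text{distinct letters of }w\}}$. Then $\rho$ is the average of $\rho^J$ over all $J$. Collecting the terms with the same $w^\circ$, write $\rho^J=\sum_u\gamma(u)x_u$, where $u$ ranges over words in $J$.

For given $u$ and $i$, there are $O(N^{r-1})$ words of length $|u|+2r$ with $w^\circ=u$ in which $n_i$ occurs twice. So $\gamma(u)$ is a sum of at most $dN$ martingale differences, each $O(N^{-1-|u|/2})$. By Azuma's inequality, w.o.p. $|\gamma(u)|\le N^{-1/3-|u|/2}$ for all $u$.

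The coefficients $\gamma(u)$ depend only on signs having an index outside $J$. Condition on those signs and apply Lemma 5. This gives $\|\rho^J\|=O(N^{-1/3})$ w.o.p., uniformly in $J$. Average over $J$ using (A). ∎

## 5. The sharp bound on low levels

Fix a non-constant self-adjoint polynomial $P$, and put $X=P(Z)$. For $\alpha>0$ consider the following statement.

**(H$_\alpha$)** For every $\lambda>\|P(s)\|$ and $\omega\ge1$, w.o.p. the restriction of $X$ to $\operatorname{span}\{x_A:|A|\le\omega N^\alpha\}$ has norm at most $\lambda$.

**Lemma 7.** (H$_\alpha$) holds for $\alpha=1/(20(\deg P+2))$.

*Proof.* After rescaling, assume $\|P(s)\|\le1<\lambda$. Let $p=\lfloor N^{2\alpha}\rfloor$. We first show that
$$\mathbb E\tau(X^{2p})\le2.\tag{7}$$
Write $\|\cdot\|_r$ for the $L^r$ norm of the trace $\mathbb E\tau$. By (2) and comparison with commuting Rademacher variables, $\|\sum c_ix_i\|_r\le\sqrt r$ for even $r$ and real $c_i$ with $\sum c_i^2\le1$.

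Fix $M$. One at a time, replace each generator by $M^{-1/2}$ times a sum of $M$ new generators in the same block, with independent signs. At a given step, let $u$ be either the old generator or its replacement, and give it the coefficient $z$ in place of $N^{-1/2}$. The polynomial becomes $X_0+\sum_{j\ge1}z^jX_j$. By Hölder's inequality,
$$\|X_j\|_{2p}\le B:=Cp^{(\deg P)/2}\qquad(j\ge1),$$
where $C\ge1$ does not depend on $M$.

Let $\varphi(z)=\sum_j\varphi_jz^j$ be the expected trace of the $2p$th power. Put $z_0=1/(4pB)$. Hölder's inequality gives
$$\sum_j|\varphi_j|z_0^j\le\Big(\|X_0\|_{2p}+\frac1{2p}\Big)^{2p}\le e(1+\varphi_0).$$
The coefficients $\varphi_0,\varphi_1,\varphi_2$ are the same for both choices of $u$. Indeed, $\varphi_1=0$, and in $\varphi_2$ only terms with two equal new letters survive.

Let $\zeta=N^{-1/2}/z_0$, so that $\zeta\le N^{-2/5}$. The two values of $1+\varphi(N^{-1/2})$ differ by at most $2e\zeta^3(1+\varphi_0)$, and each is at least $(1-e\zeta)(1+\varphi_0)$. Their ratio is therefore $1+O(N^{-6/5})$.

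After $dN$ steps we reach the model with blocks of size $NM$. Letting $M\to\infty$ gives
$$1+\mathbb E\tau(X^{2p})\le(1+o(1))\big(1+\tau_Q(P(s)^{2p})\big)\le 2+o(1),$$
which proves (7).

Let $\Delta$ be the dimension of the subspace in (H$_\alpha$). Then $\log\Delta=O(N^\alpha\log N)=o(p)$. A unit vector $\psi$ in this subspace has operator norm at most $\sqrt\Delta$ as an element of $\mathcal A$. By Jensen's inequality,
$$\|X\psi\|_{L^2}^{2p}\le\tau(\psi^*X^{2p}\psi)\le\Delta\,\tau(X^{2p}).$$
Now apply (7) and Markov's inequality. ∎

## 6. From low levels to all levels

**Proposition 8.** (H$_\alpha$) implies (H$_{\alpha+1/3}$).

Put $K=N^\alpha$ and $K'=N^{\alpha+1/3}$. For $I\subset[dN]$, define
$$\mathcal H(I,\omega)=\operatorname{span}\{x_A:\ |A|\le\omega K',\ |A\setminus I|\le\omega K\}.$$
Let $\|y\|_{I,\omega}$ be the norm of $y:\mathcal H(I,\omega)\to L^2(\mathcal A)$. This seminorm increases with $I$ and $\omega$. The cases $I=\emptyset$ and $I=[dN]$ correspond to (H$_\alpha$) and (H$_{\alpha+1/3}$).

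**Lemma 9.** Fix the signs.

(a) If $z_1,\dots,z_r\in\mathcal A$ have total degree at most $K$, then their product maps $\mathcal H(I,\omega)$ into $\mathcal H(I,\omega+1)$, and $\|z_1\cdots z_r\|_{I,\omega}\le\prod_i\|z_i\|_{I,\omega+1}$.

(b) For $y\in\mathcal A_T$, the seminorm $\|y\|_{I,\omega}$ can be computed inside $L^2(\mathcal A_T)$, and it equals $\|y\|_{I\cap T,\omega}$. For every $y\in\mathcal A$, we have $\|E_Ty\|_{I,\omega}\le\|y\|_{I\cap T,\omega}$.

(c) Let $R\subset T$ and $y\in\mathcal A_T$. Let the $\chi_i$ be independent uniform signs for $i\in R$, and fixed signs otherwise. Let $\phi$ be a polynomial of degree at most $K$ in $(\chi_i)_{i\in R}$, with coefficients in $\mathcal H(I,\omega)\cap L^2(\mathcal A_T)$. Then
$$\mathbb E_\chi\|\alpha_\chi(y)\phi\|^2\le\|y\|^2_{I\setminus R,\,\omega+1}\ \mathbb E_\chi\|\phi\|^2 .$$

*Proof.* (a) is immediate.

(b) Decompose $L^2(\mathcal A)=\bigoplus_{B\subset T^c}L^2(\mathcal A_T)x_B$. An element of $\mathcal A_T$ acts in the same way on every summand, and the constraints defining $\mathcal H(I,\omega)$ are weakest for $B=\emptyset$. For the last claim, use $(E_Ty)\psi=E_T(y\psi)$ for $\psi\in L^2(\mathcal A_T)$.

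(c) The fixed signs act by a diagonal unitary, which does not change the seminorms. So assume they equal $1$. Define a unitary on $L^2(\chi)\otimes L^2(\mathcal A_T)$ by
$$\Theta(\chi^B\otimes x_A)=\chi^{B'}\otimes x_Ax_{B'},\qquad B'=B\triangle(A\cap R).$$
Applying $\alpha_\chi(x_i)$ to $\chi^B\otimes x_A$ does not change $B'$. Hence $\Theta\,\alpha_\chi(y)=(1\otimes y)\Theta$. Moreover $x_Ax_{B'}=\pm x_{(A\setminus R)\cup B}$. This vector lies in $\mathcal H(I\setminus R,\omega+1)$ whenever $x_A\in\mathcal H(I,\omega)$ and $|B|\le K$. ∎

*Proof of Proposition 8.*

**Step 1: an interpolation.** For $0\le\theta\le d$, let $I_\theta=\{1,\dots,\lfloor\theta N\rfloor\}$ and
$$\lambda(\theta)=\inf\{\lambda':\ \text{for every }\omega\ge1,\ \|X\|_{I_\theta,\omega}\le\lambda'\text{ w.o.p.}\}.$$
This function is non-decreasing, and it is finite by Lemma 4.

It is also continuous. For $\theta<\theta'$, let $X''$ be obtained from $X$ by setting $x_i=0$ for $i\in I_{\theta'}\setminus I_\theta$. By Lemma 4, $\|X-X''\|\le C\sqrt{\theta'-\theta}$ w.o.p., with $C$ independent of $\theta,\theta'$. By Lemma 9(b), $\|X''\|_{I_{\theta'},\omega}=\|X''\|_{I_\theta,\omega}$. So $\lambda(\theta')\le\lambda(\theta)+2C\sqrt{\theta'-\theta}$.

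By (H$_\alpha$), $\lambda(0)\le\|P(s)\|$. It suffices to show $\lambda(d)=\lambda(0)$. Suppose instead that $\lambda:=\lambda(d)>\lambda(0)$. Let $\theta>0$ be the smallest point with $\lambda(\theta)=\lambda$. Put $I=I_\theta$ and $a=\lceil\theta\rceil$.

**Step 2: constants.** For $n\in B_a$, let $Z'$ and $X'$ be $Z$ and $X$ with $x_n$ set to zero. Then
$$X^{[n]}=N^{-1/2}\sum_\nu u_\nu x_nu_\nu',$$
where the $u_\nu,u_\nu'$ are finitely many fixed polynomials in $Z'$. Choose $C_P\ge1$ with $\sum_\nu\|u_\nu\|\|u_\nu'\|\le C_P$ w.o.p. Using the minimality of $\theta$, choose in this order:

- $\delta_0>0$ with $(1-|q_{aa}|)(\theta-\delta_0-a+1)>\delta_0$;
- $\lambda_1\in(\lambda(\theta-\delta_0),\lambda)$, and $C_1=3C_P/(\lambda-\lambda_1)$;
- $\delta\in(0,\delta_0]$ with $160C_1^2\delta<1/10$;
- $\lambda_2\in(\lambda(\theta-\delta),\lambda)$;
- an even $k$ with $\max(\lambda_1,\lambda_2)^k\le\lambda^k/20$;
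- $\lambda_3>\lambda$ with $\lambda_3^k\le2\lambda^k$.

None of these depends on $\omega$. Put
$$f=X^k,\qquad D=k\deg P,\qquad g=\eta=\lambda^k/10,\qquad\sigma=C_1\lambda^kN^{-1/2},$$
and fix any $\omega\ge1$.

**Step 3: the process.** Let $T_0=[dN]\setminus(I\setminus I_{\theta-\delta})$. Add the missing indices $n_1,\dots,n_L\in B_a$ one at a time; there are $L\le\delta N+1$ of them. Define $v_l,y_l$ by (6). They are self-adjoint, $\mathcal F_l$-measurable elements of $\mathcal A_{T_l}$ of degree at most $D$. Since $I\cap T_0=I_{\theta-\delta}$, Lemma 9(a,b) and (A) give $\|y_0\|_{I,\omega}\le\lambda_2^k+o(1)$ w.o.p. So the event $\Gamma_0=\{\|y_0\|_{I,\omega}\le g\}$ holds w.o.p.

For $i\in I_{\theta-\delta_0}\cap B_a\subset T_0$, generate the sign $\varepsilon_{n_li}$ as follows, independently for all $l$ and $i$. With probability $1-|q_{aa}|$, put $i$ in a set $R_l$ and choose the sign uniformly. Otherwise set it equal to $\operatorname{sgn}q_{aa}$. By the choice of $\delta_0$, w.o.p. $|R_l|\ge\delta_0N+1$.

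Let $\mathcal G_l$ be generated by $\mathcal F_{l-1}$, the sets $R_1,\dots,R_l$, and the signs $\varepsilon_{n_li}$ for $i\in T_{l-1}\setminus R_l$. These $\sigma$-fields increase. Given $\mathcal G_l$, the signs $\varepsilon_{n_li}$ with $i\in R_l$ are independent and uniform.

**Step 4: estimates for one step.** Fix $l\ge1$. Write $n=n_l$, $T=T_{l-1}$, $R=R_l$ and $\chi_i=\varepsilon_{ni}$. W.o.p.,
$$\|X'\|_{I,\omega+3}\le\lambda_3,\qquad\|X'\|_{I\setminus R,\omega+3}\le\lambda_1.\tag{8}$$
The first bound holds because $\|X-X'\|=O(N^{-1/2})$ w.o.p. For the second, first take a deterministic $R\subset I\cap B_a$ with $|R|\ge\delta_0N+1$. A permutation of $B_a$ maps $I\setminus R$ into $I_{\theta-\delta_0}$ and preserves the law of the model. So the bound holds w.o.p., uniformly in such $R$. Finally, the random set $R$ is independent of the signs not involving $n$.

Let $\mathbb E'$ denote the average over all signs having an index outside $T_l$. Then $v_l=x_nW_\chi$, where
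$$
W_\chi=N^{-1/2}\,\mathbb E'E_T\sum_{r=0}^{k-1}\sum_\nu\alpha_\chi(X'^{\,r}u_\nu)\,u_\nu'X'^{\,k-1-r}.\tag{9}
$$
Given $\mathcal G_l$, this is an $\mathcal A_T$-valued polynomial of degree at most $D$ in $(\chi_i)_{i\in R}$.

Let $\mathcal L$ be the space of functions $\phi$ in Lemma 9(c), with norm $(\mathbb E_\chi\|\phi\|^2)^{1/2}$. Put $h=CN^{-1/2}$, with a large constant $C$ depending on $k$. Let $\Gamma_l\in\mathcal G_l$ be the event that

1. $\|W_\chi\|\le h$ for all values of $(\chi_i)_{i\in R}$;
2. multiplication by $W_\chi$ has norm at most $\sigma$ on $\mathcal L$;
3. multiplication by $\alpha_\chi(y_{l-1})$ has norm at most $g$ on $\mathcal L$.

We claim that $\Gamma_l$ holds w.o.p. The norms and seminorms of $X',u_\nu,u'_\nu$ used below depend only on $R$ and on signs not involving $n$. On functions of these, $\mathbb E'$ is conditional expectation given $\mathcal G_l$, so (A) applies.

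Condition 1 follows from (9), Lemma 4 and (A).

For condition 2, fix the signs averaged by $\mathbb E'$, and let $\phi\in\mathcal L$. The function $u_\nu'X'^{\,k-1-r}\phi$ still has degree at most $K$ in $\chi$, and its coefficients lie in $\mathcal H(I,\omega+1)$. Apply Lemma 9(c) to it in the algebra $\mathcal A_{[dN]\setminus\{n\}}$, and then use Lemma 9(a). Since $E_T$ is a contraction on $L^2$, the norm in condition 2 is at most
$$
N^{-1/2}\,\mathbb E'\sum_{r,\nu}\|u_\nu\|\|u_\nu'\|\ \|X'\|^r_{I\setminus R,\omega+3}\ \|X'\|^{k-1-r}_{I,\omega+3}.
$$
By (8) and (A), w.o.p. this is at most
$$N^{-1/2}\Big(\frac{C_P\lambda_3^k}{\lambda_3-\lambda_1}+\frac1N\Big)\le\sigma .$$

For condition 3, Lemma 6 and (A) give $\|y_{l-1}-\mathbb E'E_TX'^{\,k}\|=o(1)$ w.o.p. By Lemma 9(a,b), (8) and (A), w.o.p.
$$\|y_{l-1}\|_{I\setminus R,\omega+1}\le\lambda_1^k+o(1)\le g.$$
Lemma 9(c) now gives condition 3. This proves the claim.

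**Step 5: applying Lemma 3.** For integers $j\le\omega K'$, let
$$\mathcal H_l^j=\operatorname{span}\{x_A:\ A\subset T_l,\ |A|\le j,\ |A\setminus I|\le\omega K\},$$
which is zero for $j<0$. Let $M_l^j$ be the compression of $y_l$ to $\mathcal H_l^j$. Since $n\in I$,
$$\mathcal H_l^j=\mathcal H_{l-1}^j\oplus\mathcal H_{l-1}^{j-1}x_n.$$
In the picture (1), the projection $\Pi$ onto this space is diagonal and does not depend on $\chi$. So $M_l^j\cong H+V$, where
$$
H=M_{l-1}^j\oplus M_{l-1}^{j-1},\qquad V=(U_\chi\otimes1)G_\chi,\qquad G_\chi=\Pi\Big(W_\chi\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\Big)\Pi .
$$
Put $Y_\chi=\Pi(\alpha_\chi(y_{l-1})\otimes1)\Pi$ and $m=\lfloor K/(2D)\rfloor$. Then
$$H^mV=(U_\chi\otimes1)Y_\chi^mG_\chi,\qquad V^2=V^*V=G_\chi^*G_\chi.$$

Condition on $\mathcal G_l$ and suppose $\Gamma_l$ holds. Let $\mathcal L'$ be the space of polynomials in $(\chi_i)_{i\in R}$ of degree at most $K$ with coefficients in the range of $\Pi$. On $\mathcal L'$, multiplication by $G_\chi$ has norm at most $\sigma$, and multiplication by $Y_\chi$ has norm at most $g$.

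Each of $G_\chi,G_\chi^*,Y_\chi$ raises the degree by at most $D$. Starting from a constant vector $\psi$, we therefore stay in $\mathcal L'$ for $2m$ multiplications, and may replace these operators by their compressions to $\mathcal L'$. The compression of $G_\chi^*$ is the adjoint of that of $G_\chi$, so it too has norm at most $\sigma$. Hence
$$\mathbb E_\chi\|H^mV\psi\|^2\le h^2g^{2m}\|\psi\|^2,\qquad\mathbb E_\chi\langle\psi,V^{2m}\psi\rangle\le\sigma^{2m}\|\psi\|^2 .$$
Together with $\|V\|\le h$, these are the hypotheses of Lemma 3, with $\kappa=1/2$.

Take $\beta=K'\log^2N$. Then $\beta h=O(N^{\alpha-1/6}\log^2N)=o(m)$, so $e^{2\beta h}2^{-m}\le1/N$. Thus, on $\Gamma_l$,
$$\mathbb E[\Phi(M_l^j)\mid\mathcal G_l]\le e^{16\beta\sigma^2/\eta+1/N}\big(\Phi(M_{l-1}^j)+\Phi(M_{l-1}^{j-1})\big).$$

**Step 6: the contradiction.** On $\Gamma_0$ we have $\Phi(M_0^j)=e^{3\beta g}\dim\mathcal H_0^j$. By the choice of $\delta$,
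$$16L\sigma^2/\eta=160C_1^2\lambda^kL/N\le g.$$
The dimensions satisfy $\dim\mathcal H_l^j=\dim\mathcal H_{l-1}^j+\dim\mathcal H_{l-1}^{j-1}$. Induction on $l$ therefore gives, for $j=\lfloor\omega K'\rfloor$,
$$\mathbb E\big[\mathbf 1_{\Gamma_0\cap\dots\cap\Gamma_L}\Phi(M_L^j)\big]\le e^{4\beta g+d}\dim\mathcal H(I,\omega).$$
Here $\log\dim\mathcal H(I,\omega)=O(K'\log N)=o(\beta)$. By Markov's inequality, w.o.p. the largest eigenvalue of $M_L^j$ is at most $5g=\lambda^k/2$.

By Lemma 6, $\|y_L-X^k\|\le N^{-1/4}$ w.o.p. So w.o.p. every unit vector $\psi\in\mathcal H(I,\omega)$ satisfies
$$\|X\psi\|^k\le\langle\psi,X^k\psi\rangle\le\lambda^k/2+N^{-1/4}.$$
This holds for every $\omega$ with the same $k$. Hence $\lambda(\theta)\le2^{-1/k}\lambda<\lambda$, a contradiction. ∎

*Proof of Theorem 2.* By Lemma 7 and three applications of Proposition 8, (H$_\alpha$) holds for some $\alpha>1$. For large $N$, the subspace in (H$_\alpha$) is then the whole space. By Borel–Cantelli and (3), $\|P(Z)\|\to\|P(s)\|$ almost surely for each self-adjoint $P$. For general $P$, apply this to $P^*P$. Approximating by polynomials with coefficients in $\mathbb Q+i\mathbb Q$ gives a single null set for all $P$. The last assertion is the known value $\|s_1\|=2/\sqrt{1-q}$ (see [9, §2.3]). ∎

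## 7. Proof of Theorem 1

**Part 3.** Choose $r>1$ with $\mathbb P(\sqrt t\,|\mu|>r)>0$. There is $c>0$ such that, almost surely, the set $A=\{j<N:|w_{Nj}|>r\}$ has at least $cN$ elements for all large $N$. The matrix entry of $S_1+S_1^*$ between $e_A$ and $e_{A\cup\{N\}}$ then has modulus at least $N^{-1/2}r^{cN}$.

**Part 1 for $t=1$.** Here $|\mu|\le1$ and $\mathbb E\mu^2=1$, so $\mu=\pm1$. Thus $b_i+b_i^*=x_i$ with $\varepsilon_{ij}=\mu_{ij}$. Apply Theorem 2 with all $q_{ab}=q$.

**Part 2.** This implies part 1 for $t<1$. Now all $|w_{ij}|\le1$. Call $\operatorname{span}\{e_A:|A|=k\}$ *level $k$*.

*High levels are negligible.* Put $\Delta(A)=\sum_{i\notin A}\prod_{j\in A}|w_{ij}|$. The summands are independent, lie in $[0,1]$, and have mean at most $t^{|A|/2}$. Hence $\mathbb Ee^{\Delta(A)}\le\exp(2dNt^{|A|/2})$.

Let $m=\lceil\log^2N\rceil$. A union bound shows that w.o.p. $\Delta(A)\le2dNt^{|A|/2}+\log^4N$ for all $|A|\le m$. Since $\Delta$ decreases under inclusion and $Nt^{m/2}\to0$, it follows that
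$$\Delta(A)\le2dNt^{|A|/2}+2\log^4N\quad\text{for all }A.$$

Consider the matrix of $\sqrt N S_a^*$ from level $k$ to level $k+1$. Its absolute column sum at $A$ is at most $\Delta(A)$. Its absolute row sum at $B$ is at most
$$\sum_{i\in B}\prod_{j\in B\setminus\{i\}}|w_{ij}|\le\min(k+1,\ 3\log^4N).$$
Indeed, if $|B|>m$, this sum is at most $m+\Delta(B')$ for any $m$-element subset $B'\subset B$. By the Schur test, almost surely for large $N$ and all $k$,
$$\|S_a^*|_{\text{level }k}\|^2\le2d(k+1)t^{k/2}+6N^{-1}\log^8N.\tag{10}$$

*The relations hold on each fixed level.* For $i\ne j$ we have $b_ib_j^*=t\mu_{ij}b_j^*b_i$. Put $\Xi_{ij}=t\mu_{ij}-q$ for $i\neq j$, and $\Xi_{ii}=-q$. Then
$$
S_aS_c^*-qS_c^*S_a=\frac{\delta_{ac}}N\sum_{i\in B_a}b_ib_i^*+\frac1N\sum_{i\in B_a,\,j\in B_c}\Xi_{ij}b_j^*b_i .
$$
On level $k$ we have $\sum_i b_i^*b_i\le k$. So the last term has norm at most $k\|\Xi\|/N$ there, which tends to zero almost surely by (4).

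The operator $N^{-1}\sum_{i\in B_a}b_ib_i^*$ is diagonal, with entries $N^{-1}\sum_{i\in B_a\setminus A}\prod_{j\in A}w_{ij}^2$. By Hoeffding's inequality and a union bound, these converge almost surely to $t^k$, uniformly over $|A|=k$.

*Identification of the limit.* Fix an outcome for which all these statements hold, and a free ultrafilter $\mathcal U$ on $\mathbb N$. Let $\mathcal K_k$ be the Hilbert space ultraproduct of the $k$th levels. The $S_a$ induce bounded operators $\tilde S_a$ on $\bigoplus_k\mathcal K_k$, which lower the level by one and satisfy
$$\tilde S_a\tilde S_c^*-q\tilde S_c^*\tilde S_a=\delta_{ac}t^k\quad\text{on }\mathcal K_k.\tag{11}$$
We have $\lim_{\mathcal U}\|P(S,S^*)\|=\|P(\tilde S,\tilde S^*)\|$. This is clear if the operators are first truncated to finitely many levels, and (10) makes the truncation error arbitrarily small.

The joint kernel $\mathcal N_k$ of the $\tilde S_a$ in $\mathcal K_k$ is non-zero for every $k$, because $\binom{dN}k>d\binom{dN}{k-1}$ for large $N$. The Fock operators $S_a^\infty$ also satisfy (11), by [4]. Their joint kernel on level $k$ contains $\xi^{\otimes k}\neq0$, where $\xi$ is a unit vector orthogonal to the $d$ chosen vectors.

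These properties determine all polynomial norms. Choose an orthonormal basis of each $\mathcal N_k$. For a basis vector $v\in\mathcal N_k$, take the closed span of the vectors $\tilde S_{a_1}^*\cdots\tilde S_{a_r}^*v$. Moving annihilation operators to the right by (11) shows that these subspaces are reducing and mutually orthogonal. It also shows that the representation on each of them is unitarily equivalent to a representation $\pi_k$ depending only on $k,q,t,d$.

These subspaces span the whole space, by induction on the level, since $\mathcal K_k\ominus\mathcal N_k$ is the closed span of the $\tilde S_a^*\mathcal K_{k-1}$. Hence
$$\|P(\tilde S,\tilde S^*)\|=\sup_k\|\pi_k(P)\|.$$
The same argument gives the same value for $\|P(S^\infty,S^{\infty*})\|$. Since $\mathcal U$ was arbitrary, part 2 follows. ∎
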